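\documentclass[11pt,a4paper]{article}
\usepackage[hmarginratio=1:1,bmargin=1.3in]{geometry}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{pifont}
\usepackage{enumerate}
\newcommand{\xmark}{\ding{55}}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{ques}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\cores}{\mathrm{cor}}
\newcommand{\dv}{\mathrm{div}}

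\title{On the Properness Conjecture over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $K$ be the function field of a normal complex variety $X$ and let $G$ be a connected reductive $K$-group. The geometric case of the Properness Conjecture predicts that a $G$-torsor over $K$ is determined, up to finitely many possibilities, by its localizations at the prime divisors of $X$. We prove that this holds for every $G$ if and only if $\dim X\leq 2$. The conjecture fails even for reduced norms, and over $\bar\Q$: we exhibit a division algebra of prime degree over the function field of an abelian threefold for which the local norms have infinitely many classes modulo the global ones.
\end{abstract}

\section{Introduction}

Consider a normal, geometrically integral variety $X$ over a field $k$, with function field $K$, and a connected reductive $K$-group $G$. Each prime divisor of $X$ defines a discrete valuation $v$ of $K$, with completion $K_v$. This gives a global-to-local map
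\[\lambda_{G,X}:H^1(K,G)\to\prod_{v\in X^{(1)}}H^1(K_v,G),\]
which is called \emph{proper} if its fibers are finite. This article deals with the following question.

\begin{ques}\label{ques}
Assume that $k$ has characteristic $0$ and is of type (F), that is, it has finitely many extensions of each degree. Is $\lambda_{G,X}$ proper?
\end{ques}

\noindent The analogous statement over number fields is a theorem of Borel and Serre. A positive answer to Question \ref{ques} is predicted by the geometric case of the \emph{Properness Conjecture}, as formulated by I.~Rapinchuk in \cite{Rap26}. The conjecture also has an arithmetic case, which concerns finitely generated fields. We refer to \cite{RR20} for its links with good reduction and the genus problem.

Several cases of Question \ref{ques} have a positive answer. In \cite[\S6]{RR21}, A.~and I.~Rapinchuk treat tori over varieties of any dimension. When $X$ is a curve, they collect results for several families of simple groups, including those of type $G_2$, in \cite[Thm.~7.13]{RR20}. Related finiteness theorems for tori and groups of multiplicative type defined over $k$ are proved in \cite{RR23} and \cite{RRoy26}.\\

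We show that the answer is negative in general. Over $\C$, we determine exactly the varieties for which it is positive for all $G$. Denote by $\Sha(K,G)$ the set of classes in $H^1(K,G)$ that become trivial over $K_v$ for \emph{every} discrete valuation $v:K^\times\twoheadrightarrow\Z$. This set lies in the kernel of $\lambda_{G,X}$ for every model $X$ of $K$.

\begin{thm}\label{thm main}
Let $k$ be an algebraically closed field of characteristic $0$. Let $X$ be a normal $k$-variety of dimension $d$, with function field $K$.
\begin{enumerate}[(1)]
\item If $d\leq 2$, then $\lambda_{G,X}$ is proper for every connected reductive $K$-group $G$.
\item If $d=3$, or if $d\geq 3$ and $k=\C$, then there is a semisimple simply connected $K$-group $G$ such that $\Sha(K,G)$ is infinite.
\end{enumerate}
\end{thm}

Our second theorem shows that finiteness already fails for reduced norms. Recall that $H^1(K,\SL_1(D))=K^\times/\Nrd(D^\times)$ for a central simple $K$-algebra $D$. We write $(a,b)_\ell$ for the symbol algebra of degree $\ell$ attached to $a,b\in K^\times$ and to a fixed primitive $\ell$-th root of unity.

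\begin{thm}\label{thm norms}
Let $k$ be an algebraically closed field of characteristic $0$ and let $\ell\equiv 1\pmod 3$ be a prime. Let $E$ be the Fermat cubic curve over $k$, with a $\Q$-rational origin. Set $K:=k(E^3)$ and let $(x,y,z)\in E^3(K)$ be the generic point. Given an endomorphism $\pi$ of $E$ of degree $\ell$, choose a non-zero point $T\in\ker\pi$ and a function $f\in k(E)$ with divisor $\ell(T)-\ell(0)$, and set
\[D_\pi:=(f(x),f(y))_\ell.\]
Then the group $\Sha(K,\SL_1(D_\pi))$ is infinite. Moreover, if $\bar\pi$ is the conjugate of $\pi$, there is an isomorphism
\[\Sha(K,\SL_1(D_\pi))\oplus\Sha(K,\SL_1(D_{\bar\pi}))\cong H^3_\nr(E^3,\Z/\ell).\]
\end{thm}

The algebra $D_\pi$ is unramified on $E^3$, so that $\SL_1(D_\pi)$ has good reduction everywhere.\\

The source of infiniteness in both theorems is the existence of threefolds whose Chow group $\CH^2/\ell$ is infinite. This was discovered by Schoen \cite{Sch02}, for $E^3$ and $\ell\equiv1\pmod 3$, and Scavia \cite{Sca23} extended his result to all $\ell>5$. Totaro \cite{Tot16} obtained it for all $\ell$ on a very general principally polarized complex abelian threefold, and noted that the Witt group of such a threefold is infinite.

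These works give infinitely many unramified classes of degree $3$. What remains is to realize them by torsors under a \emph{single} group. For $\ell=2$ this is a short deduction from the theory of quadratic forms. For Theorem \ref{thm norms}, one has to show that infinitely many of the classes are multiples of one and the same Brauer class. This is the main new point of the article.

We prove it in Section \ref{sec general} as a general statement on isogenies (Theorem \ref{thm general}), which we combine with complex multiplication in Section \ref{sec norms} to obtain Theorem \ref{thm norms}. Section \ref{sec low} contains the first part of Theorem \ref{thm main}, which follows formally from known cases of Serre's Conjecture II. The second part is proved in Section \ref{sec counter}, along with counterexamples for split groups. Table \ref{table} gives an overview.

\begin{table}[h!]
\begin{center}
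\begin{tabular}{|c||c|c|c|}
\hline
$G$ & $d\leq2$ & $d=3$ & $d\geq4$\\ \hline\hline
torus \cite{RR21} & \checkmark & \checkmark & \checkmark\\ \hline
$\mathrm{PGL}_n$ & \checkmark & \checkmark & \checkmark\\ \hline
$\SL_1(D)$ & \checkmark & \xmark & ?\\ \hline
split $\Spin_n$ & \checkmark & \xmark & \xmark\\ \hline
\end{tabular}
\hspace{2em}
\framebox{\begin{tabular}{r l}
\checkmark~: & always proper\\
\xmark~: & counterexamples exist\\
?~: & not decided here
\end{tabular}}
\caption{Question \ref{ques} for complex varieties of dimension $d$.}\label{table}
\end{center}
\end{table}

\section{A general result on isogenies}\label{sec general}

From now on, $k$ is an algebraically closed field of characteristic $0$ and $\ell$ is a prime. We fix an isomorphism $\mu_\ell\cong\Z/\ell$ over $k$. Cohomology is \'etale, with coefficients in $\Z/\ell$ when none are displayed. For a central simple algebra $D$ of degree $\ell$ over a field $K\supset k$, we denote by $[D]\cup K^\times$ the subgroup of $H^3(K)$ formed by the classes $[D]\cup(c)$ with $c\in K^\times$.

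\begin{thm}\label{thm general}
For $i=1,2$, let $\psi_i:E_i\to E_i'$ be an isogeny of degree $\ell$ between elliptic curves over $k$. Let $T_i$ generate its kernel and let $f_i\in k(E_i)$ have divisor $\ell(T_i)-\ell(0)$. Let $B$ be a smooth projective connected $k$-curve and set
\[\psi:=\psi_1\times\psi_2\times\id:\quad X:=E_1\times E_2\times B\to X':=E_1'\times E_2'\times B.\]
Let $K:=k(X)$ and $D:=(f_1,f_2)_\ell$. Then
\[\psi^*H^3_\nr(X')\subset[D]\cup K^\times.\]
In particular, $\Sha(K,\SL_1(D))$ contains a subgroup isomorphic to $\psi^*H^3_\nr(X')$.
\end{thm}

We will use the following known results.

\begin{enumerate}[(A)]
\item A field of transcendence degree at most $d$ over $k$ has cohomological dimension at most $d$ (cf.~\cite[II.\S4.2]{Ser97}).

\item Let $Y$ be a smooth connected $k$-variety. The group $H^i_\nr(Y)$ consists of the classes in $H^i(k(Y))$ with trivial residues along all prime divisors of $Y$. By \cite{BO74}, it is the group of global sections of the Zariski sheaf associated to $U\mapsto H^i(U)$. Thus unramified classes can be pulled back along arbitrary morphisms of smooth varieties, and $\eta\in H^i_\nr(Y)$ has a value $\eta(P)\in H^i(F)$ at every point $P\in Y(F)$, for every field $F/k$. These operations are compatible with each other. There is moreover an exact sequence
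\[H^3_\nr(Y)\to\CH^2(Y)/\ell\to H^4(Y).\]
As $H^4(Y)$ is finite, $H^3_\nr(Y)$ is infinite whenever $\CH^2(Y)/\ell$ is.

\item Let $\theta$ be an unramified class on a smooth projective curve over a field $F/k$. Then the expression
\[\Big\langle\theta,\sum a_jP_j\Big\rangle:=\sum a_j\,\cores_{F(P_j)/F}\,\theta(P_j)\]
only depends on the linear equivalence class of the divisor $\sum a_jP_j$ (cf.~\cite[\S2]{Mer08}).

\item Let $D$ be a central simple algebra of prime degree $\ell$ over a field $K/k$. An element $c\in K^\times$ is a reduced norm of $D$ if and only if $[D]\cup(c)=0$ (cf.~\cite[Thm.~12.2]{MS82}).

\item With $D$ as in (D), let $P$ be its Severi--Brauer variety. Then the kernel of $H^3(K)\to H^3(K(P))$ is $[D]\cup K^\times$. Indeed, with coefficients in $\Q/\Z(2)$, the quotient of this kernel by $[D]\cup K^\times$ is the torsion subgroup of $\CH^2(P)$ by \cite[Thm.~4.1]{Pey95}. This subgroup is trivial in prime degree by \cite[\S8]{MS82}. Finally, $H^3(K)$ injects into $H^3(K,\Q/\Z(2))$ by the Merkurjev--Suslin theorem.
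\end{enumerate}

The first lemma relates unramified classes to locally trivial torsors.

\begin{lem}\label{lem local}
Let $Y$ be a smooth projective connected $k$-variety of dimension $d$, with function field $K$.
\begin{enumerate}[(1)]
\item A class in $H^d(K)$ belongs to $H^d_\nr(Y)$ if and only if it vanishes in $H^d(K_v)$ for every discrete valuation $v$ of $K$.
\item If $d=3$ and $D$ is a central simple $K$-algebra of degree $\ell$, then $c\mapsto[D]\cup(c)$ induces an isomorphism
\[\Sha(K,\SL_1(D))\cong H^3_\nr(Y)\cap\big([D]\cup K^\times\big).\]
\end{enumerate}
\end{lem}

\begin{proof}
A class that vanishes in every completion has trivial residues. Conversely, let $\xi\in H^d_\nr(Y)$ and let $v$ be a discrete valuation of $K$. It is trivial on the divisible group $k^\times$, so it has a center on the proper variety $Y$. By (B), $\xi$ comes from the local ring of $Y$ at this center. Its image in $H^d(K_v)$ therefore comes from $H^d(\mathcal O_v)=H^d(\kappa)$, where $\mathcal O_v$ is the ring of integers of $K_v$ and $\kappa$ is its residue field. Since $\kappa$ has transcendence degree at most $d-1$ over $k$, this group is trivial by (A). This proves (1). Assertion (2) follows by applying (D) over $K$ and over each $K_v$.
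\end{proof}

We now return to the notation of Theorem \ref{thm general} and introduce an auxiliary abelian surface. Let $\hat\psi_i:E_i'\to E_i$ be the isogeny dual to $\psi_i$. The pullback of $(T_i)-(0)$ along $\hat\psi_i$ is principal, so that $f_i\circ\hat\psi_i$ is an $\ell$-th power. As $f_i$ is not an $\ell$-th power, $\hat\psi_i$ corresponds to the field extension
\begin{equation}\label{eq kummer}
k(E_i)\big(\sqrt[\ell]{f_i}\big)/k(E_i).
\end{equation}
Let $T_2'$ be a generator of $\ker\hat\psi_2$ and set
\[S:=(E_1\times E_2')/\langle(T_1,T_2')\rangle.\]
This surface comes with morphisms $n:S\to E_1'$, $p:S\to E_2$ and $m:=\psi_2\circ p:S\to E_2'$, given by
\[n(u,w)=\psi_1(u),\qquad p(u,w)=\hat\psi_2(w),\qquad m(u,w)=\ell w.\]
Via $n$, it is an $E_2'$-torsor over $E_1'$. Via $p$, it is an $E_1$-torsor over $E_2$. Each of the next two lemmas uses one of these structures.

\begin{lem}\label{lem vanishing}
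The pullback of any $\eta\in H^3_\nr(X')$ along $(n,m)\times\id:S\times B\to X'$ is zero.
\end{lem}

\begin{proof}
Set $F_0:=k(E_1'\times B)$, so that $H^3(F_0)=0$ by (A). Taking generic fibers over $E_1'\times B$, our morphism becomes a morphism of smooth projective $F_0$-curves
\[m:Y\to Y':=E_2'\times_kF_0.\]
Over an algebraic closure of $F_0$, choose a point $u_0$ of $E_1$ above the generic point of $E_1'$. Then $w\mapsto(u_0,w)$ identifies $\bar Y'$ with $\bar Y$, and $m$ becomes multiplication by $\ell$. Hence $m^*:H^1(\bar Y')\to H^1(\bar Y)$ is zero.

The class $\eta$ has trivial residues at the closed points of $Y'$. By the localization sequence, it is the generic value of a class $\tilde\eta\in H^3(Y')$. Consider the Hochschild--Serre spectral sequence
\[H^i(F_0,H^j(\bar Y'))\Rightarrow H^{i+j}(Y')\]
and the corresponding filtration $\mathrm{Fil}^\bullet$. Since $H^3(\bar Y')=0$, we have $H^3(Y')=\mathrm{Fil}^1$, and $\mathrm{Fil}^2$ is the kernel of the resulting map
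\[H^3(Y')\to H^1(F_0,H^2(\bar Y'))=H^1(F_0).\]
Let $[0]\in H^2(Y')$ be the class of the origin. For $a\in H^1(F_0)$, the class $a\cup[0]$ is sent to $\pm a$ by this map, and it vanishes at the generic point. After subtracting such a class, we may therefore assume that $\tilde\eta\in\mathrm{Fil}^2$.

Now $\mathrm{Fil}^2/\mathrm{Fil}^3$ is a subquotient of $H^2(F_0,H^1(\bar Y'))$, on which $m^*$ is zero. By functoriality of the spectral sequence, $m^*\tilde\eta$ lies in $\mathrm{Fil}^3H^3(Y)$, which is a quotient of $H^3(F_0)=0$. The pullback of $\eta$ thus vanishes in $H^3(F_0(Y))=H^3(k(S\times B))$.
\end{proof}

The next lemma is an explicit case of Lichtenbaum's description of the obstruction to representing a rational divisor class by a rational divisor (cf.~\cite{Lic69}). We give a direct proof.

\begin{lem}\label{lem divisor}
Let $F/K$ be a field extension that splits $D$ and in which $K$ is algebraically closed. Let $(x,y,z)\in X(F)$ be the generic point of $X$ and let $C$ be the fiber of $p$ above $y\in E_2(F)$. Then there is a divisor $Z$ on the $F$-curve $C$ such that $n_*Z$ is linearly equivalent to $(\psi_1(x))-(0)$ on $E'_{1,F}$.
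\end{lem}

\begin{proof}
Write $T:=T_1$. We first construct a function on the surface $E_1\times E_1$, with coordinates $(u,x)$. The divisor
\[\Theta:=\{u=x-T\}-\{u=x\}-\{u=-T\}+\{u=0\}\]
is principal on the generic fiber of the second projection $\mathrm{pr}_2$. Hence there is a rational function $h$ with $\dv(h)=\Theta+\mathrm{pr}_2^*W$ for some divisor $W$ on $E_1$. Restricting to $\{u_0\}\times E_1$ for a general $u_0\in E_1(k)$, we get $(u_0+T)-(u_0)+W\sim0$, that is, $W\sim(0)-(T)$. After multiplying $h$ by a function of $x$, we may assume that $W=(0)-(T)$.

The translates of $\Theta$ by the $\ell$ multiples of $(T,0)$ add up to zero. The product of the corresponding translates of $h$ has therefore divisor $\ell\,\mathrm{pr}_2^*W$. Rescaling $h$ by an element of $k^\times$, we obtain
\begin{equation}\label{eq norm}
\prod_{i=0}^{\ell-1}h(u+iT,x)=f_1(x)^{-1}.
\end{equation}
From now on we view $h$ as a function of $u$, that is, as an element of $F(E_1)^\times$.

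By \eqref{eq kummer}, the fiber of $\hat\psi_2$ above $y$ is the spectrum of $L:=F(\sqrt[\ell]{f_2(y)})$. This is a field of degree $\ell$ over $F$, since $f_2(y)$ is not an $\ell$-th power in $K$ and $K$ is algebraically closed in $F$. The quotient map $E_1\times E_2'\to S$ thus induces an \'etale Galois cover $q:E_{1,L}\to C$. Its group is generated by an element $\sigma$ that acts on $L$ as a generator of $\mathrm{Gal}(L/F)$, and on $F(E_1)$ by $g(u)\mapsto g(u+T)$. The cover $q$ identifies $E_{1,L}$ with $C_L$, and $n_L$ then becomes $\psi_1$.

Let $\Delta:=(x)-(0)$, seen as a divisor on $E_{1,L}$. By construction, we have
\[\sigma\Delta-\Delta=\dv(h).\]
Since $F$ splits $D$, there is $r\in L^\times$ with $N_{L/F}(r)=f_1(x)$. By \eqref{eq norm}, the function $rh$ has norm $1$ in the cyclic extension $L(E_1)/F(C)$. Hilbert's Theorem 90 gives $g\in L(E_1)^\times$ with $rh=g/\sigma g$. Then $\Delta+\dv(g)$ is $\sigma$-invariant. As $q$ is \'etale, this divisor equals $q^*Z$ for some divisor $Z$ on $C$. Over $L$, we have
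\[(n_*Z)_L=\psi_{1*}(\Delta+\dv(g))\sim(\psi_1(x))-(0).\]
The lemma follows, because $\mathrm{Pic}(E'_{1,F})\to\mathrm{Pic}(E'_{1,L})$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm general}]
Let $\eta\in H^3_\nr(X')$ and let $F$ be the function field of the Severi--Brauer variety of $D$. By (E), it is enough to show that the image of $\psi^*\eta$ in $H^3(F)$ is zero. This image is $\theta(\psi_1(x))$, where $\theta$ is the unramified class on $E'_{1,F}$ obtained by pulling back $\eta$ along $t\mapsto(t,\psi_2(y),z)$.

The restriction of $\eta$ to the surface $\{0\}\times E_2'\times B$ is zero by (A), so that $\theta(0)=0$. Let $Z=\sum a_jP_j$ be the divisor given by Lemma \ref{lem divisor}. Each $P_j$ is an $F(P_j)$-point of $S$ with $p(P_j)=y$, and hence $m(P_j)=\psi_2(y)$. Using (C), we get
\[\theta(\psi_1(x))=\langle\theta,n_*Z\rangle=\sum_ja_j\,\cores_{F(P_j)/F}\,\eta\big(n(P_j),m(P_j),z\big).\]
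Every term of the sum is zero by Lemma \ref{lem vanishing} and (B). This proves the inclusion. The last assertion follows from Lemma \ref{lem local}.(2).
\end{proof}

\section{Proof of Theorem \ref{thm norms}}\label{sec norms}

The isogeny $\psi$ in Theorem \ref{thm general} has degree $\ell^2$, so $\psi^*$ could have finite image even when $H^3_\nr(X')$ is infinite. We use complex multiplication to exclude this. We keep the notation of Theorem \ref{thm norms} and set $H:=H^3_\nr(E^3)$ and $\mathcal O:=\mathrm{End}(E)=\Z[\omega]$, where $\omega$ is a primitive cube root of unity.

\begin{lem}\label{lem bilinear}
Let $\xi\in H$ and let $F/k$ be a field extension. The map $E(F)^3\to H^3(F)$ defined by $\xi$ is additive in each variable, and
\[\xi(\alpha a,b,c)=\xi(a,\alpha b,c)\qquad\text{for all }\alpha\in\mathcal O\text{ and }a,b,c\in E(F).\]
\end{lem}

\begin{proof}
By (A), the pullback of $\xi$ along any morphism $E^2\to E^3$ is zero. In particular,
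\[\xi(0,b,c)=0\qquad\text{and}\qquad\xi(\alpha a,a,c)=0.\]
The divisor $(a+a')-(a)-(a')+(0)$ is principal on $E_F$. The first equality and (C) thus give additivity in the first variable, and the other variables are treated in the same way. Applying the second equality to $a+b$, we then find $\xi(\alpha a,b,c)=-\xi(\alpha b,a,c)$. For $\alpha=1$, this says that $\xi$ is antisymmetric in its first two variables. Hence $-\xi(\alpha b,a,c)=\xi(a,\alpha b,c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm norms}]
By Lemma \ref{lem bilinear}, the formula $\alpha\cdot\xi:=(\alpha\times\id\times\id)^*\xi$ makes $H$ a module over $\mathcal O/\ell$, and
\[(\alpha\times\alpha\times\id)^*\xi=\alpha^2\cdot\xi.\]
Since $\ell\equiv1\pmod3$, we have $\ell=\pi\bar\pi$ with $\pi$ and $\bar\pi$ coprime, so that $\mathcal O/\ell=\mathcal O/\pi\times\mathcal O/\bar\pi$. It follows that
\begin{equation}\label{eq decomposition}
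H=\pi^2H\oplus\bar\pi^2H\qquad\text{and}\qquad\pi^2H=\{\xi\in H:\bar\pi\cdot\xi=0\}.
\end{equation}

Set $I_\pi:=H\cap([D_\pi]\cup K^\times)$. This group is isomorphic to $\Sha(K,\SL_1(D_\pi))$ by Lemma \ref{lem local}.(2). Theorem \ref{thm general}, applied with $\psi_1=\psi_2=\pi$ and $B=E$, gives $\pi^2H\subset I_\pi$. Conversely, $\bar\pi$ is the isogeny dual to $\pi$, so $f\circ\bar\pi$ is an $\ell$-th power. Pullback along $\bar\pi\times\id\times\id$ therefore kills $[D_\pi]$, and hence $I_\pi$. By \eqref{eq decomposition}, we get $I_\pi=\pi^2H$. Likewise $I_{\bar\pi}=\bar\pi^2H$, which gives the announced isomorphism.

Schoen's theorem states that $\CH^2(E^3)/\ell$ is infinite for every prime $\ell\equiv1\pmod3$, over every algebraically closed field of characteristic $0$ (cf.~\cite{Sch02}, or \cite[Thm.~1.1]{Sca23} for this formulation). By (B), the group $H$ is infinite, and hence so is one of the two summands in \eqref{eq decomposition}. Finally, choose an automorphism of $k$ that exchanges the two primitive cube roots of unity. Since $E$ is defined over $\Q$, it induces an automorphism of the scheme $E^3$ that conjugates $\pi\times\id\times\id$ to $\bar\pi\times\id\times\id$. The induced automorphism of $H$ exchanges the two summands, so both are infinite.
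\end{proof}

\begin{rem}
Apart from its last paragraph, the proof works for any elliptic curve $E$ with complex multiplication and any prime $\ell$ that is a product of two coprime conjugate elements of $\mathrm{End}(E)$. The congruence on $\ell$ comes from our use of Schoen's theorem. We do not know whether $\Sha(K,\SL_1(D))$ can be infinite for a quaternion algebra $D$ over a function field over $k$.
\end{rem}

\section{Curves and surfaces}\label{sec low}

In this section, we prove the positive part of Theorem \ref{thm main}. The reduction to finite coefficients is the one used in \cite{San81} and \cite{CTGP04}.

\begin{proof}[Proof of Theorem \ref{thm main}.(1)]
If $d\leq1$, then $H^1(K,G)$ is trivial by Steinberg's theorem (cf.~\cite[III.\S2.3]{Ser97}). Assume that $d=2$. By \cite[Lem.~1.10]{San81}, there are an integer $r\geq1$, a quasi-trivial torus $Q$ and a central extension
\[1\to\mu\to G'\to G^r\times Q\to1,\]
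where $\mu$ is finite and $G'$ is the product of a quasi-trivial torus and a semisimple simply connected group. Since $H^1(K,G)$ injects into $H^1(K,G^r\times Q)$ compatibly with localization, we may replace $G$ by $G^r\times Q$.

Every torsor under a semisimple simply connected $K$-group is trivial, by \cite{CTGP04} and \cite{dJHS11}. Thus every inner twist of $G'$ has trivial $H^1$ over $K$. By twisting, the connecting map $H^1(K,G)\to H^2(K,\mu)$ is injective. It sends each fiber of $\lambda_{G,X}$ into a coset of
\[N:=\ker\Big(H^2(K,\mu)\to\prod_{v\in X^{(1)}}H^2(K_v,\mu)\Big).\]
Choose a smooth dense open subset $U\subset X$ over which $\mu$ extends to a finite \'etale group scheme. The elements of $N$ have trivial residues along the prime divisors of $U$. By purity (cf.~\cite[\S3]{CT95}), they come from $H^2(U,\mu)$, which is finite. Hence $N$ is finite.
\end{proof}

\begin{rem}
The finiteness of $N$ holds in every dimension. Since $H^1(K,\mathrm{PGL}_n)$ injects into $H^2(K,\mu_n)$ over any field, this gives the well-known properness for $\mathrm{PGL}_n$ recorded in Table \ref{table}.
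\end{rem}

\section{Further counterexamples}\label{sec counter}

We first give examples with split groups in every dimension $d\geq3$. We then move our examples to an arbitrary function field.

\subsection{Examples where $G$ is split}

\begin{prop}\label{prop spin}
For every $d\geq3$, there is a smooth projective complex variety $X$ of dimension $d$ such that $\Sha(\C(X),\Spin_{2^d})$ is infinite, where $\Spin_{2^d}$ is the split spinor group. More precisely, this set contains infinitely many classes that remain pairwise distinct over every extension of odd degree.
\end{prop}

\begin{proof}
We take $\ell=2$. For a very general principally polarized complex abelian threefold $A$, the group $\CH^2(A)/2$ is infinite by \cite{Tot16}. Hence so is $H^3_\nr(A)$, by (B). Applying Lemma \ref{lem gabber} repeatedly, we get a smooth projective complex variety $X$ of dimension $d$ with $H^d_\nr(X)$ infinite. Set $K:=\C(X)$.

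Let $I(F)$ be the fundamental ideal of the Witt ring of a field $F$. By \cite{Voe03} and \cite{OVV07}, there is a functorial isomorphism $e_d:I^d(F)/I^{d+1}(F)\to H^d(F)$. By the Arason--Pfister theorem, a non-zero anisotropic form in $I^d(F)$ has dimension at least $2^d$ (cf.~\cite[X.\S5]{Lam05}).

Let $\xi\in H^d_\nr(X)$ be non-zero and let $q_\xi\in I^d(K)$ be an anisotropic form with $e_d(q_\xi)=\xi$. Since $K$ is a $C_d$ field, $q_\xi$ has dimension at most $2^d$, and hence exactly $2^d$. As $d\geq3$, its discriminant and its Clifford invariant are trivial. It therefore comes from a class $t_\xi\in H^1(K,\Spin_{2^d})$.

Let $v$ be a discrete valuation of $K$. By Lemma \ref{lem local}.(1), the form $q_\xi$ lies in $I^{d+1}(K_v)$, so it is hyperbolic over $K_v$ by the Arason--Pfister theorem. The spinor norm of a hyperbolic form is surjective, so that $H^1(K_v,\Spin_{2^d})\to H^1(K_v,\mathrm{SO}_{2^d})$ has trivial kernel. Hence $t_\xi\in\Sha(K,\Spin_{2^d})$.

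Finally, over any extension $F/K$, the class $t_\xi$ determines the image of $\xi$ in $H^d(F)$. When $[F:K]$ is odd, $H^d(K)\to H^d(F)$ is injective, so the classes $t_\xi$ remain distinct over $F$.
\end{proof}

In dimension $3$, one can decide every split simply connected type.

\begin{exa}\label{ex split}
Let $K:=\C(A)$ with $A$ as above, and let $G$ be a split, almost simple, simply connected $K$-group. Then $\Sha(K,G)$ is finite if and only if $G$ is a special linear group or a symplectic group.

Indeed, these two families have no non-trivial torsors. On the other hand, for $d=3$ each form $q_\xi$ is similar to a $3$-fold Pfister form (cf.~\cite[X.\S5]{Lam05}), that is, to the norm form of an octonion algebra. This algebra splits over every $K_v$, so it defines an element of $\Sha(K,G_2)$, whose Rost invariant is $\xi$. The standard embeddings
\[G_2\subset\Spin_7\subset\Spin_n\ \ (n\geq7),\qquad\Spin_8\subset F_4\subset E_6\subset E_7\subset E_8\]
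have Rost multiplier $1$, and hence preserve the Rost invariant (cf.~\cite{GMS03}). Our classes thus remain distinct in each of these groups.

In particular, there are infinitely many pairwise non-isomorphic $K$-groups of type $G_2$ with good reduction at every discrete valuation of $K$.
\end{exa}

\subsection{Examples over a prescribed function field}

\begin{lem}\label{lem common}
Let $K_0$ and $K$ be finitely generated extensions of $k$ with the same transcendence degree $d\geq1$, and let $\ell$ be a prime. Then there is a field $K_1$ that is a finite extension of both $K_0$ and $K$, with $[K_1:K_0]$ prime to $\ell$.
\end{lem}

\begin{proof}
Write $K$ as the function field of an integral hypersurface of degree $e$ in $\mathbb P^{d+1}$. The projection to $\mathbb P^d$ from a point outside the hypersurface has degree $e$. If $e\geq2$, the projection from a smooth point of the hypersurface has degree $e-1$. Thus $K$ is a finite extension of $F:=k(t_1,\dots,t_d)$ of degree prime to $\ell$. Choose any presentation of $K_0$ as a finite extension of $F$. The \'etale $K_0$-algebra $K_0\otimes_FK$ has degree prime to $\ell$, and hence so does one of its factors $K_1$.
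\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}.(2)]
If $d=3$, set $\ell:=7$, $K_0:=k(E^3)$ and $G_0:=\SL_1(D_\pi)$, as in Theorem \ref{thm norms}. If $d\geq4$ and $k=\C$, set $\ell:=2$, and let $K_0$ and $G_0$ be the field and the group of Proposition \ref{prop spin}. In both cases, $\Sha(K_0,G_0)$ contains infinitely many classes that remain distinct over every finite extension of degree prime to $\ell$. In the first case, this holds because the classes are detected in $H^3(K_0)$ by (D).

Let $K_1$ be given by Lemma \ref{lem common}. Since $K_1/K_0$ is finite, every discrete valuation of $K_1$ lies above a discrete valuation of $K_0$. Restriction therefore maps $\Sha(K_0,G_0)$ to $\Sha(K_1,G_0)$, and the latter set is infinite. The Weil restriction $G:=R_{K_1/K}(G_{0,K_1})$ is semisimple and simply connected. By Shapiro's lemma, we have compatible bijections
\[H^1(K,G)=H^1(K_1,G_0),\qquad H^1(K_v,G)=\prod_{w\mid v}H^1(K_{1,w},G_0).\]
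Hence $\Sha(K,G)=\Sha(K_1,G_0)$ is infinite.
\end{proof}

\begin{rem}
A further Weil restriction, from $\C(X)$ to $\mathbb R(X)$, gives a negative answer to Question \ref{ques} for every real variety $X$ of dimension at least $3$. Our method says nothing about curves and surfaces over fields of type (F) that are not algebraically closed. It also leaves open the arithmetic case of the Properness Conjecture, where the relevant Chow groups are expected to be finitely generated.
\end{rem}

\appendix
\section{Raising the degree of unramified classes}

The following lemma rests on a degeneration argument due to Gabber (cf.~the appendix to \cite{CT02}). We include a proof in the case that we need. Here $\ell=2$.

\begin{lem}\label{lem gabber}
Let $X$ be a smooth projective complex variety of dimension $d$ with $H^d_\nr(X)$ infinite. Then there is a smooth projective complex variety $X^+$ of dimension $d+1$ with $H^{d+1}_\nr(X^+)$ infinite.
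\end{lem}

\begin{proof}
Let $\Omega$ be an algebraic closure of $\C(t)$. As $\Omega$ is isomorphic to $\C$, it suffices to construct $X^+$ over $\Omega$. Let $\Gamma$ be the elliptic curve $b^2=a(a-1)(a-t)$ and set $X^+:=X_\Omega\times\Gamma$. The divisor of $a$ on $\Gamma$ is divisible by $2$. Hence $\xi\mapsto\xi\cup(a)$ defines a homomorphism $H^d_\nr(X)\to H^{d+1}_\nr(X^+)$. We show that it is injective.

Set $M:=\C(X)$ and assume that $\xi\cup(a)=0$. This relation holds over $M'(a,b)$, where $M'$ is the compositum of $M$ with some finite extension of $\C(t)$. A place of this extension above $t=0$ gives a discrete valuation of $M'$ that is trivial on $M$ and has residue field $M$. Its Gauss extension to $M'(a)$ has residue field $M(a)$. The field $M'(a,b)$ is generated over $M'(a)$ by $s:=b/a$, and
\[s^2=(a-1)(a-t)/a\]
is a unit whose reduction $a-1$ is not a square. The valuation therefore extends to $M'(a,b)$ with residue field the rational function field $M(s)$, and $a$ reduces to $s^2+1$. Specializing our relation, we get $\xi\cup(s^2+1)=0$ in $H^{d+1}(M(s))$. The residue of this class at $s=\sqrt{-1}$ is $\xi$, so $\xi=0$.
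\end{proof}

\begin{thebibliography}{CTGP04}

\bibitem[BO74]{BO74}
{\bf S.~Bloch, A.~Ogus.} Gersten's conjecture and the homology of schemes. {\it Ann.~Sci.~\'Ecole Norm.~Sup.~(4)} 7, 181--201, 1974.

\bibitem[CT95]{CT95}
{\bf J.-L.~Colliot-Th\'el\`ene.} Birational invariants, purity and the Gersten conjecture. {\it Proc.~Sympos.~Pure Math.} 58, Part 1, 1--64, Amer.~Math.~Soc., 1995.

\bibitem[CT02]{CT02}
{\bf J.-L.~Colliot-Th\'el\`ene.} Exposant et indice d'alg\`ebres simples centrales non ramifi\'ees (with an appendix by O.~Gabber). {\it Enseign.~Math.~(2)} 48, 127--146, 2002.

\bibitem[CTGP04]{CTGP04}
{\bf J.-L.~Colliot-Th\'el\`ene, P.~Gille, R.~Parimala.} Arithmetic of linear algebraic groups over 2-dimensional geometric fields. {\it Duke Math.~J.} 121, 285--341, 2004.

\bibitem[GMS03]{GMS03}
{\bf S.~Garibaldi, A.~Merkurjev, J.-P.~Serre.} {\it Cohomological invariants in Galois cohomology}. University Lecture Series, No.~{\bf 28}. Amer.~Math.~Soc., 2003.

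\bibitem[dJHS11]{dJHS11}
{\bf A.~J.~de Jong, X.~He, J.~M.~Starr.} Families of rationally simply connected varieties over surfaces and torsors for semisimple groups. {\it Publ.~Math.~Inst.~Hautes \'Etudes Sci.} 114, 1--85, 2011.

\bibitem[Lam05]{Lam05}
{\bf T.~Y.~Lam.} {\it Introduction to quadratic forms over fields}. Graduate Studies in Mathematics, No.~{\bf 67}. Amer.~Math.~Soc., 2005.

\bibitem[Lic69]{Lic69}
{\bf S.~Lichtenbaum.} Duality theorems for curves over $p$-adic fields. {\it Invent.~Math.} 7, 120--136, 1969.

\bibitem[Mer08]{Mer08}
{\bf A.~Merkurjev.} Unramified elements in cycle modules. {\it J.~Lond.~Math.~Soc.~(2)} 78, 51--64, 2008.

\bibitem[MS82]{MS82}
{\bf A.~Merkurjev, A.~Suslin.} $K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism. {\it Izv.~Akad.~Nauk SSSR Ser.~Mat.} 46, 1011--1046, 1982.

\bibitem[OVV07]{OVV07}
{\bf D.~Orlov, A.~Vishik, V.~Voevodsky.} An exact sequence for $K^M_*/2$ with applications to quadratic forms. {\it Ann.~of Math.~(2)} 165, 1--13, 2007.

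\bibitem[Pey95]{Pey95}
{\bf E.~Peyre.} Products of Severi--Brauer varieties and Galois cohomology. {\it Proc.~Sympos.~Pure Math.} 58, Part 2, 369--401, Amer.~Math.~Soc., 1995.

\bibitem[RR20]{RR20}
{\bf A.~S.~Rapinchuk, I.~A.~Rapinchuk.} Linear algebraic groups with good reduction. arXiv:2005.05484.

\bibitem[RR21]{RR21}
{\bf A.~S.~Rapinchuk, I.~A.~Rapinchuk.} Properness of the global-to-local map for algebraic groups with toric connected component and other finiteness properties. arXiv:2104.14625.

\bibitem[RR23]{RR23}
{\bf A.~S.~Rapinchuk, I.~A.~Rapinchuk.} The finiteness of the Tate--Shafarevich group over function fields for algebraic tori defined over the base field. arXiv:2307.01185.

\bibitem[Rap26]{Rap26}
{\bf I.~A.~Rapinchuk.} Simple algebraic groups with good reduction, the genus problem, and unramified cohomology. arXiv:2611.11631.

\bibitem[RRo26]{RRoy26}
{\bf I.~A.~Rapinchuk, A.~Roy.} Finiteness of the Tate--Shafarevich group over function fields for groups of multiplicative type. arXiv:2607.15372.

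\bibitem[San81]{San81}
{\bf J.-J.~Sansuc.} Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres. {\it J.~Reine Angew.~Math.} 327, 12--80, 1981.

\bibitem[Sca23]{Sca23}
{\bf F.~Scavia.} Varieties over $\overline{\Q}$ with infinite Chow groups modulo almost all primes. arXiv:2307.05729.

\bibitem[Sch02]{Sch02}
{\bf C.~Schoen.} Complex varieties for which the Chow group mod $n$ is not finite. {\it J.~Algebraic Geom.} 11, 41--100, 2002.

\bibitem[Ser97]{Ser97}
{\bf J.-P.~Serre.} {\it Galois cohomology}. Springer-Verlag, Berlin, 1997.

\bibitem[Tot16]{Tot16}
{\bf B.~Totaro.} Complex varieties with infinite Chow groups modulo 2. {\it Ann.~of Math.~(2)} 183, 363--375, 2016.

\bibitem[Voe03]{Voe03}
{\bf V.~Voevodsky.} Motivic cohomology with $\Z/2$-coefficients. {\it Publ.~Math.~Inst.~Hautes \'Etudes Sci.} 98, 59--104, 2003.

\end{thebibliography}
\end{document}
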